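\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Gd}{\Gamma_{\mathrm{div}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[R\'emond's conjecture up to a logarithm]{R\'emond's conjecture up to a logarithm\\ for groups without units}
\author{Claude}
\date{Autonomous unpublished manuscript}

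\begin{abstract}
Let $\Gamma$ be a finitely generated group of algebraic numbers, with division group $\Gd$. R\'emond conjectured that the Weil height stays away from zero on $\Q(\Gd)^*\setminus\Gd$. When $\Gamma$ contains no unit of infinite order, for instance when $\Gamma\subset\Q^*$, we prove the lower bound $c/\log(2D)$ for elements of degree $D$, whatever the rank of $\Gamma$. We do not remove the logarithm in general. We do remove it in two Galois situations where roots of unbounded prime order are extracted: for splitting fields of binomials with large squarefree constant terms, and for integers of bounded house in the fields $\Q(\zeta_\ell,a^{1/\ell})$. The main tool lifts to characteristic zero a curve that passes through many small points modulo a prime.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{R\'emond's conjecture}
To a place $w$ of a number field $M$ we attach the absolute value $|\cdot|_w$ extending the usual one on $\Q$, and the weight $\omega_w=[M_w:\Q_w]/[M:\Q]$. The Weil height of $\alpha\in M$ is
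\[ h(\alpha)=\sum_w \omega_w\log^+|\alpha|_w. \]
It is independent of $M$, conjugate numbers have the same height, and its zeros in $\Qb^*$ form the group $\mu_\infty$ of roots of unity. Following \cite{Plessis}, the phrase \emph{small points of $X$ lie in $Y$} means that $h$ has a positive lower bound on $X\setminus Y$.

The division group $\Gd$ of a group $\Gamma\subset\Qb^*$ consists of the numbers having a positive power in $\Gamma$. Since $h(\gamma^{1/n})=h(\gamma)/n$, it is an obvious source of small points. R\'emond expects that the field it generates has no other source.

\begin{conj}[R\'emond, {\cite[Conjecture 3.4]{Remond}}, degree one form]\label{conj}
Let $K$ be a number field and let $\Gamma\subset K^*$ be finitely generated. Then small points of $K(\Gd)^*$ lie in $\Gd$.
\end{conj}

For $\Gamma$ of rank zero, this is a theorem of Amoroso and Dvornicich \cite{AD} when $K=\Q$, and of Amoroso and Zannier \cite{AZ} in general. It is open for every group of positive rank, including $\Gamma=\langle 2\rangle$. One of its consequences, the freeness of $K(\Gd)^*/\Gd$, was proved by Pottmeyer \cite{Pottmeyer}; see also \cite{CD}.

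Height gaps have been obtained under two kinds of restriction. The first is to extract only roots whose orders are composed of finitely many primes. This line began with Amoroso \cite{Amoroso} and Plessis \cite{PlessisSemi}, and its most recent step is due to Conti, Del Corso, Plessis and Terracini \cite{CDPT}. The second is to restrict the shape of the number. Plessis \cite{Plessis} treats linear combinations of boundedly many radicals, when all conjugates of the elements of $\Gamma$ have modulus one. Neither approach gives a bound that is uniform on the fields $\Q(\zeta_\ell,2^{1/\ell})$, where $\zeta_\ell$ is a primitive $\ell$-th root of unity and $\ell$ runs over the primes. The recent results for fields of bounded root discriminant \cite{JT} do not apply to this family either.

For an arbitrary $\alpha\in K(\Gd)^*\setminus\Gd$ of degree $D$, one can apply Delsinne's theorem on the relative Lehmer problem \cite{Delsinne} to $\alpha$ together with suitable radicals. This gives $h(\alpha)\geq c(\log 3D)^{-\kappa}$, with a large exponent $\kappa$ that grows faster than exponentially with the rank of $\Gamma$.

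\subsection{Presentation of results}
We do not prove Conjecture \ref{conj}. Our main theorem misses it by a single logarithm, with no condition on the rank, on the orders of the roots, or on the shape of $\alpha$.

\begin{thm}\label{thmA}
Let $K$ be a number field, and let $\Gamma\subset K^*$ be a finitely generated group containing no unit of infinite order. There exists $c>0$ such that every $\alpha\in K(\Gd)^*\setminus\Gd$ satisfies
\[ h(\alpha)\geq\frac{c}{\log(2D)},\qquad\text{where } D=[K(\mu_\infty,\alpha):K(\mu_\infty)]\leq[\Q(\alpha):\Q]. \]
\end{thm}

The hypothesis holds for all finitely generated subgroups of $\Q^*$. By Kronecker's theorem, it also holds for the groups of \cite{Plessis} mentioned above. For a general $\Gamma$ we only obtain a reduction to its subgroup of units (Proposition \ref{propgen}).

In the next two theorems the logarithm disappears, although the fields are Galois and the prime orders of the roots are unbounded. The first one allows infinite rank.

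\begin{thm}\label{thmB}
There are absolute constants $c,C>0$ with the following property. Let $(a_i,n_i)_{i\in I}$ be a finite or infinite family of pairs of integers $\geq2$. Assume that the $a_i$ are squarefree, pairwise coprime and coprime to every $n_j$, and that $a_i\geq n_i^C$ for all $i$. Let $L$ be the splitting field over $\Q$ of the polynomials $X^{n_i}-a_i$. Then every $\alpha\in L^*$ with $h(\alpha)<c$ belongs to $\langle a_i,\ i\in I\rangle_{\mathrm{div}}$.
\end{thm}

For example, let the $n_i$ be the primes congruent to $3$ modulo $4$, and let the $a_i$ be distinct primes congruent to $1$ modulo $4$, of size polynomial in $n_i$. Then $h(a_i^{1/n_i})\to0$, so $L$ does contain points of arbitrarily small positive height.

The second theorem keeps the radicand fixed. The house of an algebraic number is the largest modulus of its conjugates.

\begin{thm}\label{thmX}
Let $a\geq2$ be a squarefree integer and let $H\geq1$. There exists $c>0$ such that, for every prime $\ell$, every non-zero algebraic integer of $\Q(\zeta_\ell,a^{1/\ell})$ with house at most $H$ and height less than $c$ belongs to $\langle a\rangle_{\mathrm{div}}$.
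\end{thm}

In particular, the Schinzel--Zassenhaus analogue of Conjecture \ref{conj} holds uniformly in these fields: a non-zero integer outside $\langle a\rangle_{\mathrm{div}}$ has house at least $1+c'$, with $c'>0$ independent of $\ell$.

Theorems \ref{thmA} and \ref{thmB} rest on a statement about one ramified Kummer extension. Its constants involve neither the degree of the base field nor the height of the radicand.

\begin{thm}\label{thmC}
Let $n\geq2$, let $F$ be a number field containing the group $\mu_n$ of $n$-th roots of unity, and let $a\in F$. Let $S$ be a non-empty set of finite places of $F$, not dividing $n$, at which $a$ is a uniformizer. Put $\lambda=\sum_{w\in S}\omega_w\log|a|_w^{-1}$. Let $\alpha\in F(a^{1/n})^*$ have no positive power in $F$.
\begin{enumerate}[(i)]
\item If $\lambda\geq C\log n$, then $h(\alpha)\geq c$, where $c,C>0$ are absolute constants.
\item If all places of $S$ lie above one prime $p$, then $h(\alpha)\geq c/\log n$, where $c>0$ depends only on $p$ and $\lambda$.
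\end{enumerate}
\end{thm}

Silverman's discriminant inequality \cite{Silverman} gives at best a bound of order $\lambda/n$ here, because it cannot distinguish $\alpha$ from $a^{1/n}$.

Plessis \cite{Plessis} proposed to study the conjugates of $\alpha$ under the Kummer group in the complex plane. We study the same conjugates at a place dividing the radicand. Write $\tau_\xi$ for the automorphism multiplying $a^{1/n}$ by $\xi\in\mu_n$. If $N$ is a power of $p$, the $n$ points $(\xi^N,\tau_\xi\alpha^N)$ lie, modulo $a$, on a curve of degree about $n/N$. In Section \ref{seclift} we show that such a curve can be replaced by a curve over $\Qb$ once $N\gg\log n$, and that the latter must be a translate of a subtorus. Theorems \ref{thmC} and \ref{thmB} follow in Section \ref{secC}. Section \ref{secwild} disposes of wild ramification at finitely many primes, and Section \ref{secA} completes the proof of Theorem \ref{thmA}. Theorem \ref{thmX} is proved in Section \ref{secX} by a different argument, in the plane over $\F_\ell$.

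Several ideas are borrowed. The lifting argument combines congruences with multiplicities, in the tradition of Dobrowolski \cite{Dobrowolski}. It was suggested by the use of Bogomolov instability to extend pencils of low degree from a curve to a surface, see \cite{Lazarsfeld}. The use of the Frobenius map against small points on a subvariety goes back to Amoroso and David \cite{ADavid}. Section \ref{secwild} adapts the descent of \cite{Amoroso,PlessisSemi,CDPT}; we need a version that is uniform in the tame ramification.

\section{Congruences and Kummer theory}\label{seckummer}
The first lemma is Liouville's inequality, together with the standard acceleration by $p$-th powers (compare \cite{ADZ}).

\begin{lmm}\label{liouville}
Let $M$ be a number field and let $\beta\in M^*\setminus\mu_\infty$.
\begin{enumerate}[a)]
\item We have $\sum_{w\nmid\infty}\omega_w\log^+|\beta-1|_w^{-1}\leq h(\beta)+\log2$.
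\item Let $p$ be a prime and $\delta>0$. If $\sum_{w\mid p}\omega_w\min\{\log p,\log^+|\beta-1|_w^{-1}\}\geq\delta$, then $h(\beta)$ is at least a positive constant depending only on $p$ and $\delta$.
\end{enumerate}
\end{lmm}

\begin{proof}
The sum in $a)$ is at most $h(\beta-1)\leq h(\beta)+\log 2$. For $b)$, put $\eta=\exp(-\delta/2)$, so that $1/p\leq\eta<1$. The places $w\mid p$ with $|\beta-1|_w\leq\eta$ have total weight at least $\delta/(2\log p)$. If $|z-1|_w\leq\eta$, the binomial formula gives $|z^p-1|_w\leq\eta|z-1|_w$. Applying $a)$ to $\beta^{p^j}$, we get
\[ \frac{(j+1)\delta^2}{4\log p}\leq p^jh(\beta)+\log2, \]
and it remains to choose $j$ large enough.
\end{proof}

\begin{lmm}\label{semisimple}
Let $\tau$ be an automorphism of a number field $M$, let $\alpha\in M^*$ and put $u=\tau\alpha/\alpha$. If $\tau u/u\in\mu_\infty$, then $u\in\mu_\infty$.
\end{lmm}

\begin{proof}
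On the vector space $M^*\otimes\Q$, the operator $\tau$ has finite order. Hence $\tau-1$ and $(\tau-1)^2$ have the same kernel.
\end{proof}

Let $K$ be a number field and let $\Gamma\subset K^*$ be finitely generated. Put $L=K(\Gd)$ and $\cG=\Gal(L/K)$. Choose a basis $\gamma_1,\dots,\gamma_r$ of $\Gamma$ modulo torsion, and compatible systems of roots $\zeta_m$ and $\gamma_i^{1/m}$. Set $K_m=K(\zeta_m,\gamma_1^{1/m},\dots,\gamma_r^{1/m})$. The formulas
\[ \sigma\zeta_m=\zeta_m^{\chi},\qquad\sigma\gamma_i^{1/m}=\zeta_m^{t_i}\gamma_i^{1/m} \]
embed $\cG$ in $\widehat\Z^r\rtimes\widehat\Z^*$, with the law $(t,\chi)(t',\chi')=(t+\chi t',\chi\chi')$.

The ratio $m^r/[K_m:K(\zeta_m)]$ is bounded independently of $m$, see \cite{PS}. So the image of $\cG$ is open, and for some $m_0$ it contains all $(t,\chi)\equiv(0,1)$ modulo $m_0$. Replace $K$ by $K_{m_0}$, and $\Gamma$ by the free group on the $\gamma_i^{1/m_0}$. This changes neither $L$ nor $\Gd$, and it does not increase the degree $D$ of Theorem \ref{thmA}. In Sections \ref{secwild} and \ref{secA} we may therefore assume that $\Gamma$ is free on $\gamma_1,\dots,\gamma_r$ and that
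\begin{equation}\label{eqG}
\cG=\widehat\Z^r\rtimes\{\chi\in\widehat\Z^*:\chi\equiv1\bmod m_0\}.
\end{equation}
Then $\cG$ is the product of its $p$-adic components $\cG_p$. We write $\cG_p(s)$ for the subgroup of $\cG_p$ defined by $(t,\chi)\equiv(0,1)$ modulo $p^s$.

For $\sigma\in\cG$ and $\gamma\in\Gd$, the quotient $\sigma\gamma/\gamma$ is a root of unity. Hence, for $\alpha\in L^*$,
\begin{equation}\label{eqtwist}
b\in\alpha\Gd\ \Longrightarrow\ \sigma b/b\in(\sigma\alpha/\alpha)\mu_\infty\ \text{ and }\ h(\sigma b/b)\leq2h(\alpha).
\end{equation}
Finally, we quote the following result.

\begin{lmm}[R\'emond; see {\cite[Lemma 1.5]{Plessis}} and {\cite[Corollary 2.3]{Pottmeyer}}]\label{remond}
If $K'/K$ is a finite extension, then small points of $K'(\mu_\infty)^*\,\Gd$ lie in $\Gd$.
\end{lmm}

\section{Lifting a curve through small points}\label{seclift}
A polynomial has bidegree at most $(d,e)$ if its degree is at most $d$ in $x$ and at most $e$ in $y$. In this section $d$ and $e$ are positive integers.

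\begin{defn}
A \emph{configuration} is a finite set $X\subset\mu_\infty\times\Qb^*$ whose points have pairwise distinct first coordinates. We write $h(X)$ for the largest height of a second coordinate.

We say that $X$ is \emph{$\kappa$-close to bidegree $(d,e)$} if there are a number field $M$ containing all the coordinates, a finite set $S$ of finite places of $M$, real numbers $k_w\geq0$ and polynomials $G_w\in M[x,y]$ for $w\in S$, such that $\sum_{w\in S}\omega_wk_w\geq\kappa$ and:
\begin{itemize}
\item $G_w$ has bidegree at most $(d,e)$ and $w$-adic Gauss norm $1$;
\item $|G_w(\xi,a)|_w\leq\exp(-k_w)\max\{1,|a|_w\}^e$ for all $(\xi,a)\in X$.
\end{itemize}
\end{defn}

Nothing is assumed about the heights of the $G_w$, and they may be unrelated from one place to another.

\begin{prop}\label{lift}
For all $\kappa>0$ and $e$, there is an integer $B=B(\kappa,e)\geq 1$ with the following property. Let $X$ be a configuration that is $\kappa$-close to bidegree $(d,e)$, with $h(X)\leq1/B$ and $\#X\geq Bd\log(2d)$. Then some irreducible $P\in\Qb[x,y]$, with $\deg_xP\leq Bd$ and $1\leq\deg_yP\leq B$, vanishes at $\#X/B$ points of $X$ at least.
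\end{prop}

\begin{proof}
Replacing each $G_w$ by its $k$-th power multiplies $\kappa$, $d$ and $e$ by $k$. Taking $k$ large in terms of $\kappa$ and $e$, we may assume that
\begin{equation}\label{eqkappa}
\kappa>2+\log(24e).
\end{equation}
Let $T$ be the least even integer $\geq12+2\log(de)$. By the choice of $B$, we may assume that $h(X)\leq1/(8e)$ and $\#X\geq528\,Tde$.

Put $J=8T$, and let $V$ be the space of polynomials over $M$ of bidegree at most $(Jd,Je)$. Its dimension $R$ is at most $81T^2de$, which gives $\log R\leq T$. For $(\xi,a)\in X$ and $0\leq t\leq T$, consider the linear form on $V$ that sends $\Phi$ to the coefficient of $z^t$ in $\Phi(\xi,a(1+z))$. Its value at $x^iy^j$ is $\binom jt\xi^ia^j$.

\smallskip
\emph{First step: these forms have a common zero $\Phi\neq0$ in $V$.}
If not, we can select $R$ of them whose determinant $\Delta$ on the monomial basis is non-zero. Let $a_1,\dots,a_R$ be the corresponding second coordinates, and put $A_w=Je\sum_i\log^+|a_i|_w$. Then $\sum_w\omega_wA_w\leq JeRh(X)\leq RT$.

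At every finite place, $\log|\Delta|_w\leq A_w$. The binomial coefficients above are at most $\binom{8Te}{T}\leq(24e)^T$. So at an infinite place,
\[ \log|\Delta|_w\leq A_w+R\log R+RT\log(24e). \]

Now let $w\in S$. For $0\leq j\leq J$, let $V_j$ be the set of products $G_w^jQ$, where $Q$ has $w$-integral coefficients and bidegree at most $((J-j)d,(J-j)e)$. By Gauss's lemma, $V_0\supset V_1\supset\dots\supset V_J$ are saturated submodules of $V_0$ over the valuation ring. We may therefore compute $|\Delta|_w$ in a basis adapted to this flag. Call \emph{level} of a basis vector the largest $j$ for which it lies in $V_j$. The sum of the levels is
\[ \sum_{j=1}^J\operatorname{rank}V_j\geq R\sum_{j=1}^J\Big(1-\frac jJ\Big)^2\geq R\Big(\frac J3-\frac12\Big)\geq2RT. \]
The coefficients of $G_w(\xi,a(1+z))$, as a polynomial in $z$, have absolute value at most $\max\{1,|a|_w\}^e$, and this bound improves by the factor $\exp(-k_w)$ for the constant term. Each product contributing to the coefficient of $z^t$ in the $j$-th power contains the constant term at least $j-T$ times. Hence a form attached to $(\xi,a)$ has absolute value at most
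\[ \exp(-k_w(j-T))\max\{1,|a|_w\}^{Je} \]
on a vector of level $j$. It follows that $\log|\Delta|_w\leq A_w-k_wRT$.

The product formula now gives $\kappa RT\leq RT+R\log R+RT\log(24e)$. As $\log R\leq T$, this contradicts \eqref{eqkappa}.

\smallskip
\emph{Second step: $\Phi$ has a factor of high multiplicity.}
For each $(\xi,a)\in X$, the polynomial $\Phi(\xi,y)$ is divisible by $(y-a)^{T+1}$. Over $\Qb$, write $\Phi=\Phi_0\Phi_1\Phi_2$. Here $\Phi_0$ depends on $x$ only, $\Phi_1$ collects the irreducible factors involving $y$ whose multiplicity is at most $T/2$, and $\Phi_2$ collects the other factors. At most $Jd$ points of $X$ are zeros of $\Phi_0$.

Let $X'$ be the set of points of $X$ where $\Phi_0\Phi_2\neq0$, and suppose that it is non-empty. For $(\xi,a)\in X'$, the polynomial $\Phi_1(\xi,y)$ is non-zero and divisible by $(y-a)^{T+1}$. In particular $\deg_y\Phi_1>T$. A factor of $\Phi_1$ of multiplicity $t$ does not divide $\partial_y^t\Phi_1$. So a general linear combination $\Psi$ of the $\partial_y^t\Phi_1$, with $0\leq t\leq T/2$, is coprime to $\Phi_1$.

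The resultant of $\Phi_1$ and $\Psi$ with respect to $y$ is then a non-zero polynomial in $x$ of degree at most $2J^2de=128T^2de$. For $(\xi,a)\in X'$, both $\Phi_1(\xi,y)$ and $\Psi(\xi,y)$ are divisible by $(y-a)^{T/2}$. The Sylvester matrix thus has corank at least $T/2$ at $x=\xi$, and the resultant vanishes there to order at least $T/2$. Therefore $\#X'\leq256\,Tde$.

We have shown that $\Phi_2$ vanishes on all but $264\,Tde$ points of $X$, hence on at least half of $X$. The product of its distinct irreducible factors has bidegree at most $(16d,16e)$, so there are at most $16e$ of them. One of them vanishes at $\#X/(32e)$ points or more.
\end{proof}

A second application of Proposition \ref{lift}, at the prime $2$, determines the curve.

\begin{prop}\label{curve}
For all $e$, there is $B'=B'(e)\geq1$ with the following property. Let $P\in\Qb[x,y]$ be irreducible, with $\deg_xP\leq d$ and $1\leq\deg_yP\leq e$. Assume that $P$ vanishes on a configuration $Y$ with $h(Y)\leq1/B'$ and $\#Y\geq B'd\log(2d)$. Then the second coordinates of the points of $Y$ lie in a single class modulo $\mu_\infty$.
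\end{prop}

\begin{proof}
Let $\Lambda\subset\Z^2$ be the group generated by the differences of the exponents occurring in $P$. It is non-zero, since $P$ has a zero in the torus. If $\Lambda=\Z(g,u)$, then $u\neq0$ and $x^gy^u$ is constant on the irreducible curve $P=0$. The conclusion follows in this case. We now assume that $\Lambda$ has rank two and derive a contradiction.

Choose a basis $(f,0),(g,u)$ of $\Lambda$ with $0\leq g<f$ and $1\leq u\leq e$. The index $fu$ divides the determinant of any two differences of exponents, so $f\leq2de$. Put $\pi(x,y)=(x^f,x^gy^u)$. Up to a Laurent monomial, $P$ equals $P_1\circ\pi$ for an irreducible polynomial $P_1$ whose differences of exponents generate $\Z^2$. We have $1\leq\deg_yP_1\leq e$, and $d_1=\deg_xP_1$ satisfies
\[ 1\leq d_1\leq d/f+e\leq3e^2d/f. \]

Let $B=B(\log2,e)$, and let $N$ be the least power of $2$ exceeding $B$. The points $(\xi^N,a^N)$, for $(\xi,a)\in\pi(Y)$, contain a configuration $X$ with
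\[ \#X\geq\frac{\#Y}{fN}\geq\frac{B'd_1\log(2d)}{3e^2N}\qquad\text{and}\qquad h(X)\leq\frac{Ne}{B'}. \]
Take a number field containing all the data. At each place $w\mid2$, scale $P_1$ to have Gauss norm $1$, and define $G_w$ by raising its coefficients to the power $N$. Then $P_1(x,y)^N\equiv G_w(x^N,y^N)$ modulo $2$. Since $P_1$ vanishes on $\pi(Y)$, the configuration $X$ is $(\log 2)$-close to bidegree $(d_1,e)$.

If $B'$ is large enough, Proposition \ref{lift} applies to $X$. It provides $Q\neq0$, of bidegree at most $(Bd_1,B)$, such that $P_1$ and $Q(x^N,y^N)$ have at least $\#X/B$ common zeros. Again for $B'$ large, this number exceeds the B\'ezout bound $2NBd_1e$. So $P_1$ divides $Q(x^N,y^N)$.

The same then holds for the $N^2$ polynomials $P_1(\zeta x,\zeta'y)$ with $\zeta,\zeta'\in\mu_N$. No two of them are proportional, because the differences of exponents of $P_1$ generate $\Z^2$. Comparing degrees in $y$ gives $N^2\leq NB$, which contradicts the choice of $N$.
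\end{proof}

Applying Proposition \ref{curve} to the polynomial given by Proposition \ref{lift}, we obtain the statement that we shall use.

\begin{cor}\label{corlift}
For all $\kappa>0$, there is $E\geq1$ with the following property. Let $X$ be a configuration that is $\kappa$-close to bidegree $(d,1)$, with $h(X)\leq1/E$ and $\#X\geq Ed\log(2d)$. Then at least $\#X/E$ points of $X$ have their second coordinates in a single class modulo $\mu_\infty$.
\end{cor}

\section{Proof of Theorems \ref{thmC} and \ref{thmB}}\label{secC}
\begin{proof}[Proof of Theorem \ref{thmC}]
Put $\theta=a^{1/n}$ and $M=F(\theta)$. By Eisenstein's criterion, $M/F$ is cyclic of degree $n$ and totally ramified at each $w\in S$. We identify $w$ with its extension to $M$, which has the same weight. For $\xi\in\mu_n$, let $\tau_\xi\in\Gal(M/F)$ send $\theta$ to $\xi\theta$. Consider the subgroup
\[ W=\{\rho\in\Gal(M/F):\rho\alpha/\alpha\in\mu_\infty\}. \]
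It is a proper subgroup, since no positive power of $\alpha$ lies in $F$.

Let $E$ be given by Corollary \ref{corlift}, with $\kappa=1$ in case (i) and $\kappa=\lambda$ in case (ii). Choose $E'\geq E$ such that $x\geq4E\log x$ for all $x\geq E'$. In case (i), put $C=4E'$ and $N=1$. In case (ii), let $N$ be the least power of $p$ with $N\geq4E\log n$, so that $N\leq4pE\log n$. If $Nh(\alpha)>1/E$ there is nothing to prove, so we assume that $Nh(\alpha)\leq1/E$.

\smallskip
\emph{First step: the index of $W$ is at most $E'$.}
We may assume that $n\geq E'$. Since $N$ is coprime to $n$, the set
\[ X=\{(\xi^N,\tau_\xi\alpha^N):\xi\in\mu_n\} \]
is a configuration of $n$ points, and $h(X)\leq1/E$. Put $d=\lceil n/(4E\log n)\rceil$. Then $d\leq n$ and
\[ Ed\log(2d)\leq n/2+2E\log n\leq n. \]

Let $w\in S$, and suppose first that $|\alpha|_w\leq1$. Write $\alpha=\sum_{0\leq i<n}c_i\theta^i$ with $c_i\in F$. The non-zero terms have distinct valuations, so $|c_i|_w\leq1$ for all $i$. Put $f_w(x)=\sum_{i<d}(c_i\theta^i)^Nx^i$. For all $\xi\in\mu_n$ we have
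\[ |\tau_\xi\alpha^N-f_w(\xi^N)|_w\leq
\begin{cases}|a|_w^{d/n}&\text{in case (i)},\\ \max\{|p|_w,|a|_w^{Nd/n}\}\leq|a|_w&\text{in case (ii)},\end{cases} \]
because in case (ii) the $N$-th power map is additive modulo $p$. We take $G_w=y-f_w(x)$. If $|\alpha|_w>1$, we build $f_w$ from $1/\alpha$ instead and take $G_w=1-yf_w(x)$.

In case (i) we have $\lambda d/n\geq1$. So in both cases $X$ is $\kappa$-close to bidegree $(d,1)$, and Corollary \ref{corlift} gives $\#W\geq n/E$.

\smallskip
\emph{Second step: conclusion.}
Let $\tau$ generate $\Gal(M/F)$, and put $u=\tau\alpha/\alpha$ and $\beta=\tau u/u$. Since $\tau\notin W$, Lemma \ref{semisimple} shows that $\beta\notin\mu_\infty$. At each $w\in S$, total ramification shows that $u$ is a unit and that $\beta\equiv1$ modulo $w$.

For $\rho\in W$, the quotient $\rho\beta/\beta$ is a root of unity congruent to $1$ modulo $w$, so its order is coprime to $n$. The product $\eta$ of these quotients can therefore be written $\eta=\zeta^{\#W}$, where $\zeta$ is a power of $\eta$. Put $\beta_0=\zeta\beta$. Then $\beta_0\equiv1$ modulo each $w\in S$, and $\beta_0^{\#W}=\prod_{\rho\in W}\rho\beta$ is fixed by $W$. For $\rho\in W$, the quotient $\rho\beta_0/\beta_0$ is thus an $n$-th root of unity congruent to $1$, hence equal to $1$.

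So $\beta_0$ lies in the fixed field of $W$, which has degree at most $E'$ over $F$. Consequently
\[ |\beta_0-1|_w\leq|a|_w^{1/E'}\quad(w\in S),\qquad h(\beta_0)\leq4h(\alpha). \]
In case (i), Lemma \ref{liouville} $a)$ gives $4\log2\leq\lambda/E'\leq4h(\alpha)+\log2$. In case (ii), Lemma \ref{liouville} $b)$ applies with $\delta=\lambda/E'$. In both cases we obtain a lower bound for $h(\alpha)$ of the required form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We may assume that $I$ is finite. Let $\theta_i=a_i^{1/n_i}>0$. Let $F_0$ be the field generated by all the groups $\mu_{n_j}$, and put $F_i=F_0(\theta_j,\ j\neq i)$. The primes dividing $a_i$ are unramified in $F_i$. So $[L:F_i]=n_i$, and Theorem \ref{thmC} (i) applies to $L/F_i$ with $\lambda=\log a_i$.

If $c$ is small enough, each group $\Gal(L/F_i)$ therefore fixes $\alpha$ modulo $\mu_\infty$. These groups generate $\Gal(L/F_0)$. Hence $\sigma\mapsto\sigma\alpha/\alpha$ is a character of $\Gal(L(\mu_\infty)/\Q(\mu_\infty))$, and Kummer theory gives
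\[ \alpha=b\prod_i\theta_i^{u_i},\qquad b\in\Q(\mu_\infty)^*,\quad u_i\in\Z. \]

For every $\sigma\in\Gal(\Qb/\Q)$, the number $\sigma b/b\in\Q(\mu_\infty)$ has the same height as $\sigma\alpha/\alpha$. By \cite{AD}, non-zero heights in $\Q(\mu_\infty)$ are at least $(\log5)/12$. So if $c\leq(\log5)/24$, all the $\sigma b/b$ are roots of unity. It follows that $b\bar b$ is rational and that $b/\bar b\in\mu_\infty$.

Up to a root of unity, we thus have $\alpha=\prod_pp^{x_p}$, where $x_p\in u_i/n_i+\frac12\Z$ if $p\mid a_i$, and $x_p\in\frac12\Z$ if $p$ divides no $a_i$. Since $|x_p|\log p\leq h(\alpha)<c$, we have $|x_p|<1/4$. Therefore $x_p$ vanishes when $p$ divides no $a_i$, and it is constant on the prime divisors of each $a_i$. As the $a_i$ are squarefree, the theorem follows.
\end{proof}

\section{Wild ramification}\label{secwild}
We return to the notation of Section \ref{seckummer}, with the normalization \eqref{eqG}. The constants of the next proposition are independent of $m$, even though $K_m/K$ may be highly ramified above $p$.

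\begin{prop}\label{wild}
For each prime $p$, there are an integer $s_p\geq2$ and a real number $c_p>0$ with the following property. Let $s\geq s_p$, let $m$ be coprime to $p$, and let $b\in K_{mp^{s+1}}^*$. If $h(\sigma b/b)<c_p$ for all $\sigma\in\cG$, then $b\in K_{mp^s}^*\,\Gd$.
\end{prop}

\begin{proof}
Fix a place $w$ of $L$ above $p$. Let $v$ be its restriction to $K$, and let $e_0$ be the ramification index of $v$ over $p$. The extensions $K_m/K$ with $p\nmid m$ are tamely ramified at $w$, so the wild inertia group $P$ of $w$ is contained in $\cG_p$. As $K(\mu_{p^\infty})/K$ has infinite wild ramification at $w$, we can fix $\tau_0=(t_0,\chi_0)\in P$ such that $k=\ord_p(\chi_0-1)$ is finite and at least $2$. For $s>2k$, put
\[ \tau=\tau_0^{p^{s-2k}}\qquad\text{and}\qquad M=K_{mp^{s+1}}. \]

\smallskip
\emph{First step: the closed normal subgroup generated by $\tau$ contains $\cG_p(s)$.}
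The element $\tau_0^{p^i}=(t,\chi)$ satisfies $t\in p^i\Z_p^r$ and $\ord_p(\chi-1)=i+k$. In particular $\tau\in\cG_p(s-2k)$. The commutator of $(t',1)$ and $(t,\chi)$ is $((1-\chi)t',1)$. So our subgroup contains $p^{s-k}\Z_p^r\times\{1\}$. It also contains $\tau^{p^k}$, hence $(0,\chi_0^{p^{s-k}})$. This last element topologically generates $\{0\}\times(1+p^s\Z_p)$, and the claim follows.

\smallskip
\emph{Second step: a congruence.}
Identify $\cG_p$ with the Galois group of $\bigcup_iK_{p^i}$ over $K$, and let $I\subset\cG_p$ be the inertia group of $w$, with its upper ramification filtration $(I^x)$. It is a $p$-adic Lie group of positive dimension. The groups $I\cap\cG_p(i)$ form its congruence filtration for the affine representation $\cG_p\subset\mathrm{GL}_{r+1}(\Z_p)$. By Sen's theorem \cite{Sen}, there is a constant $c_0$ such that
\[ I^{ie_0+c_0}\subset I\cap\cG_p(i)\subset I^{ie_0-c_0} \]
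for all large $i$. Put $u=(s-2k)e_0-c_0$. For $s$ large, we have $u>1$, $\tau\in I^u$ and $I^{u-1}\subset\cG_p(s-k')$, where $k'\geq2k$ is independent of $s$. Put $\Omega=p^{(r+1)(k'+1)}$. This bounds the order of the image of $\cG_p(s-k')$ in $\Gal(M/K)$.

Let $G$ be the decomposition group of $w$ in $\Gal(M/K)$. Its wild inertia subgroup is the image of $P$, so it injects into $\Gal(K_{p^{s+1}}/K)$. The upper numbering is compatible with quotients. Hence $G^x$ is identified with the image of $I^x$ for every $x>0$. Thus $\tau\in G^u$ and $\#G^{u-1}\leq\Omega$.

In the lower numbering, $G^u=G_{\psi(u)}$, where
\[ \psi(u)=\int_0^u[G_0:G^x]\,dx\geq\frac{\#G_0}{\Omega}. \]
For every $z\in M^*$, the normalized valuation of $\tau z/z-1$ at $w$ is at least $\psi(u)$, see \cite[Chapter IV]{Serre}. That of $p$ is $e_0\#G_0$. Therefore
\begin{equation}\label{eqwild}
|\tau z/z-1|_w\leq p^{-1/(e_0\Omega)}\qquad(z\in M^*).
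\end{equation}

\smallskip
\emph{Third step: descent.}
The element $\tau$ has at most $\Omega$ conjugates in $\Gal(M/K)$, and $\sigma\tau\sigma^{-1}$ satisfies \eqref{eqwild} at the place $\sigma w$. So each conjugate $\tau'$ satisfies \eqref{eqwild} at a set of places of $M$ of total weight at least $\omega_v/\Omega$. By Lemma \ref{liouville} $b)$, we can choose $c_p$, independent of $s$ and $m$, so that the hypothesis forces $\tau'b/b\in\mu_\infty$.

The elements $\rho\in\cG$ with $\rho b/b\in\mu_\infty$ form an open subgroup. By the first step, it contains $\cG_p(s)$. Let $\rho=(t,\chi)\in\cG_p(s)$ and $\zeta=\rho b/b$. Since $\rho^p\in\cG_p(s+1)$ fixes $b$, we have $\zeta^{1+\chi+\dots+\chi^{p-1}}=1$. The exponent is $p$ times a unit of $\widehat\Z$, because $s\geq2$. So $\zeta^p=1$, which shows that $b^p\in K_{mp^s}$.

The field $M$ is generated over $K_{mp^s}$ by the $p$-th roots of $\zeta_{p^s}$ and of the $\gamma_i^{1/p^s}$. Kummer theory now gives $b\in K_{mp^s}^*\,\Gd$.
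\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{secA}
We first allow $\Gamma$ to contain units.

\begin{prop}\label{propgen}
Let $K$ be a number field, let $\Gamma\subset K^*$ be finitely generated, and let $U$ be the group of algebraic units contained in $\Gamma$. There are a finite extension $K'/K$ and a constant $c>0$ such that every $\alpha\in K(\Gd)^*$ with
\[ h(\alpha)<\frac c{\log(2D)},\qquad D=[K(\mu_\infty,\alpha):K(\mu_\infty)], \]
belongs to $K'(U_{\mathrm{div}})^*\,\Gd$.
\end{prop}

\begin{proof}
We use the normalization \eqref{eqG}. Let $\Sigma$ be the finite set of finite places $v$ of $K$ with $\ord_v(\Gamma)\neq0$. For $v\in\Sigma$, let $p_v$ be the residue characteristic, and write $\Gamma=\Gamma_v\times\langle g_v\rangle$, where $\Gamma_v$ is the kernel of $\ord_v$ on $\Gamma$. Since $U=\bigcap_v\Gamma_v$, the groups $\Hom(\Gamma/\Gamma_v,\Z)$ generate a subgroup of finite index $\iota$ in $\Hom(\Gamma/U,\Z)$. Let $\mathcal P$ be the set of primes dividing
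\[ \iota\prod_{v\in\Sigma}p_v(p_v-1)\,\ord_v(g_v). \]
Put $m_1=\prod_{p\in\mathcal P}p^{s_p}$ and $K'=K_{m_1}$.

Let $\alpha$ be as in the statement, with $c$ small. By \eqref{eqtwist}, we can apply Proposition \ref{wild} repeatedly at the primes of $\mathcal P$. We obtain an element $b\in\alpha\Gd$ of the field $M=K_{m_1m}$, for some $m$ with no prime factor in $\mathcal P$. By \eqref{eqG},
\[ \Gal(M/K'(\zeta_m))=\Hom(\Gamma,\mu_m), \]
and each element of this group extends to an automorphism of $L$ fixing $K(\mu_\infty)$.

Let $v\in\Sigma$. The subgroup $T_v=\Hom(\Gamma/\Gamma_v,\mu_m)$ is cyclic of order $m$, and its fixed field is $F=K'(\zeta_m,\Gamma_v^{1/m})$. We claim that $T_v$ fixes $b$ modulo $\mu_\infty$.

Choose a place $v'$ of $K'$ above $v$. The ramification index of $v'$ over $v$ divides $(p_v-1)$ times a power of $m_1$. So $\ord_{v'}(g_v)$ is coprime to $m$. Hence there is a uniformizer $a\in K'$ at $v'$ of the form $g_v^jx^m$, with $j$ coprime to $m$ and $x\in K'$. Then $M=F(a^{1/m})$. The extension $F/K'$ is unramified above $v'$, since $p_v\nmid m$. So $a$ is a uniformizer at every place of the set $S$ of places of $F$ above $v'$. The corresponding number $\lambda=\omega_{v'}\log|a|_{v'}^{-1}$ depends only on $K'$ and $v'$.

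Let $\tau$ generate $T_v$, and let $n$ be the size of the orbit of $b\mu_\infty$ under $T_v$. Then $n$ divides $m$, and $n\leq D$ by \eqref{eqtwist}. The quotient $\tau^nb/b$ is a root of unity, so it is fixed by $\tau$. Therefore $u=\tau b/b$ is fixed by $\tau^n$, which means that $u\in F(a^{1/n})$.

Suppose that $n\geq2$. We have $h(u)\leq2h(\alpha)<2c/\log n$. If $c$ is small enough, Theorem \ref{thmC} (ii) shows that a positive power of $u$ lies in $F$. Then $\tau u/u\in\mu_\infty$, and Lemma \ref{semisimple} gives $u\in\mu_\infty$. This contradicts $n\geq2$ and proves the claim.

As $m$ is coprime to $\iota$, the groups $T_v$ generate $\Hom(\Gamma/U,\mu_m)$, whose fixed field is $K'(\zeta_m,U^{1/m})$. On this group, $\sigma\mapsto\sigma b/b$ is a character. It therefore equals $\sigma\mapsto\sigma\gamma^{1/m}/\gamma^{1/m}$ for some $\gamma\in\Gamma$. Thus $b\gamma^{-1/m}\in K'(\zeta_m,U^{1/m})$, as required.
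\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Here $U_{\mathrm{div}}=\mu_\infty$. If $h(\alpha)<c/\log(2D)$ with $c$ small enough, Proposition \ref{propgen} places $\alpha$ in $K'(\mu_\infty)^*\,\Gd$. Lemma \ref{remond} then places it in $\Gd$.
\end{proof}

\section{Proof of Theorem \ref{thmX}}\label{secX}
Let $\ell$ be an odd prime not dividing $a$. Put $\zeta=\zeta_\ell$ and $\theta=a^{1/\ell}>0$, and define $\tau_\xi$ as before. The ring $\Z[\zeta,\theta]$ is much smaller than the ring of integers of $\Q(\zeta,\theta)$ at the primes above $\ell$. We shall show that a fixed power of a small integer lies in $\Z[\zeta,\theta]$ nevertheless.

Let $\beta=\sum_{0\leq i<\ell}b_i\theta^i$ be an algebraic integer, with $b_i\in\Q(\zeta)$. Then $\ell b_i\theta^i=\sum_{\xi\in\mu_\ell}\xi^{-i}\tau_\xi\beta$ is an algebraic integer. Since $a$ is squarefree and its prime factors are unramified in $\Q(\zeta)$, we get $\ell b_i\in\Z[\zeta]$. So we can write
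\begin{equation}\label{eqc}
\ell\beta=\sum_{0\leq i,j<\ell}c_{ij}\theta^i\zeta^j,\qquad c_{ij}\in\Z.
\end{equation}
Define $g:\F_\ell^2\to\F_\ell$ by $g(i,j)=c_{ij}a^i$ for $0\leq i,j<\ell$.

\begin{lmm}\label{orth}
We have $\sum_{z\in\F_\ell^2}g(z)Q(z)=0$ for every $Q\in\overline{\F}_\ell[x,y]$ of degree at most $\ell-2$.
\end{lmm}

\begin{proof}
Write $\sum c_{ij}x^iy^j=\sum C_{uv}(x-a)^u(y-1)^v$. Then $a^uC_{uv}=\sum c_{ij}a^i\binom iu\binom jv$. So it suffices to show that $\ell\mid C_{uv}$ whenever $u+v\leq\ell-2$.

Let $\nu$ be an $\ell$-adic valuation with $\nu(\ell)=1$, so that $\nu(\zeta-1)=1/(\ell-1)$. By \eqref{eqc}, for all $\xi\in\mu_\ell$,
\begin{equation}\label{eqval}
\nu\Big(\sum_{\ell\,\nmid\, C_{uv}}C_{uv}(\xi\theta-a)^u(\zeta-1)^v\Big)\geq1.
\end{equation}
The numbers $\xi\theta-a$ are the roots of $(x+a)^\ell-a$. If $\ell^2\nmid a^\ell-a$, they have valuation $1/\ell$. The terms in \eqref{eqval} then have the pairwise distinct valuations $u/\ell+v/(\ell-1)$. Each of these is therefore at least $1$, which forces $u+v\geq\ell-1$.

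If $\ell^2\mid a^\ell-a$, the Newton polygon shows that the $\ell$ numbers $(\xi\theta-a)/(\zeta-1)$ are $\nu$-integral. Their residues are pairwise distinct. Suppose that the least value $k$ of $u+v$ in \eqref{eqval} is at most $\ell-2$. Dividing by $(\zeta-1)^k$, we see that the non-zero polynomial $\sum_{u+v=k}C_{uv}x^u$ over $\F_\ell$ vanishes at these $\ell$ residues. This is impossible.
\end{proof}

The next lemma describes the functions of small support that have this orthogonality property. Its first half is a classical Cayley--Bacharach argument (compare \cite{EP}).

\begin{lmm}\label{lines}
Assume that the support $Z$ of $g$ is non-empty and that $\sqrt{2\#Z}\leq\ell/100$. Then $Z$ is contained in a union of $s\leq\sqrt{2\#Z}$ lines of $\F_\ell^2$ with the following property. Each of these lines contains more than $\ell-s$ points of $Z$ lying on none of the others. At these points, $g$ is given by a rational function of degree less than $s$ in an affine parameter of the line.
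\end{lmm}

\begin{proof}
Let $\Phi\in\overline{\F}_\ell[x,y]$ be a non-zero polynomial of least degree $s$ vanishing on $Z$. It is squarefree, and $s\leq\sqrt{2\#Z}$ by counting monomials. Write $\Phi=\Phi_1\Psi$, with $\Phi_1$ irreducible of degree $d$. Let $\mathcal C$ be the projective curve defined by $\Phi_1$, and put $Z_1=\{z\in Z:\Psi(z)\neq0\}$. This is a subset of $\mathcal C$, non-empty by the minimality of $s$.

By Lemma \ref{orth}, we have $\sum_{z\in Z_1}g(z)\Psi(z)Q(z)=0$ for all $Q$ of degree at most $k=\ell-2-s+d$. Every section of $\mathcal O_{\mathcal C}(k)$ comes from such a polynomial. So the ideal sheaf $\mathcal I$ of $Z_1$ on $\mathcal C$ satisfies $H^1(\mathcal C,\mathcal I(k))\neq0$. Serre duality gives a non-zero map $\mathcal I(k)\to\mathcal O_{\mathcal C}(d-3)$. As $\mathcal C$ is integral, this map is injective with a cokernel of finite length. Comparing Euler characteristics gives $kd-\#Z_1\leq d(d-3)$, that is,
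\[ \#Z_1\geq d(\ell+1-s). \]

If $\mathcal C$ is not defined over $\F_\ell$, it has at most $d^2$ rational points by B\'ezout's theorem. If it is defined over $\F_\ell$ and $2\leq d<\ell$, it has at most $d(d+\ell-1)/2$ points in $\F_\ell^2$, by the bound of St\"ohr and Voloch for absolutely irreducible plane curves over a prime field \cite{SV}. Since $d\leq s\leq\ell/100$, both bounds are smaller than $d(\ell+1-s)$. Hence $\mathcal C$ is a line defined over $\F_\ell$.

On this line, the function $g\Psi$ is orthogonal to all polynomials of degree at most $\ell-1-s$ in the parameter. It is therefore given by a polynomial of degree less than $s$. Dividing by $\Psi$ proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmX}]
Fix a prime $p\mid a$ and a power $q$ of $p$ with $q\geq20000$. Put $N=q^4$. By Northcott's theorem, we may assume that $\ell$ is large in terms of $a$ and $q$. Let $\alpha$ be as in the theorem, and apply the above to $\beta=\alpha^N$.

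\smallskip
\emph{First step: most of the $c_{ij}$ vanish.}
As in Cassels \cite{Cassels}, let $\cM(z)$ denote the mean of $|z'|^2$ over the conjugates $z'$ of $z$. For $|z|\leq H$ we have $|z|^{2N}\leq1+2NH^{2N}\log^+|z|$. So for $c$ small enough,
\begin{equation}\label{eqM}
\sum_i\theta^{2i}\cM(b_i)=\cM(\beta)<2.
\end{equation}

In \eqref{eqc}, we are free to add a constant to each row $(c_{ij})_j$. We choose it so that the median of the row is $0$; in particular, one entry of the row is $0$. Let $\bar c_i$ be the mean of the row. Parseval's identity gives $\sum_j(c_{ij}-\bar c_i)^2\leq\ell^2\cM(b_i)$. By the condition on the median, the left-hand side is at least $\ell\bar c_i^2/2$. Hence $\sum_jc_{ij}^2\leq3\ell^2\cM(b_i)$, and
\begin{equation}\label{eqmass}
\sum_{i,j}c_{ij}^2\leq6\ell^2.
\end{equation}

The integer $\alpha$ lies in the ring $\Z[1/\ell,\zeta,\theta]$, in which $p$ divides $\theta^\ell$. So $\alpha^{q^3}\equiv f(\theta^{q^3})$ modulo $p$ for some $f\in\Z[1/\ell,\zeta][x]$ of degree less than $\ell/q^3$. Raising to the power $q$ gives $\beta\equiv f(\theta^{q^3})^q$ modulo $q$. Hence there is a set $A$ of at most $2\ell/q^2$ indices such that $\ell b_i\in q\Z[\zeta]$ for $i\notin A$. Since each row has a zero entry, we get
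\begin{equation}\label{eqdiv}
q\mid c_{ij}\qquad\text{for all } i\notin A\text{ and all }j.
\end{equation}
By \eqref{eqmass} and \eqref{eqdiv}, at most $8\ell^2/q^2$ of the $c_{ij}$ are non-zero.

\smallskip
\emph{Second step: $g=0$.}
Suppose not. Then Lemma \ref{lines} applies, with $s\leq4\ell/q\leq\ell/5000$. By \eqref{eqmass}, for one of the $s$ lines, the sum of $c_{ij}^2$ over the points lying on no other line is at most $6\ell^2/s$. Let $R$ be the rational function attached to this line, and put $B=25\sqrt{\ell/s}$. Discarding the points where $|c_{ij}|>B$, we are left with a set $J$ of at least $0.99\,\ell$ points of the line at which
\[ 0<|c_{ij}|\leq B\qquad\text{and}\qquad g=R\neq0. \]

Assume first that $i$ is constant on the line. Then $R$ takes at most $2B$ values on $J$. If $R$ were non-constant, we would have $\#J\leq2Bs<0.8\,\ell$. So $R$ is constant. As $2B<\ell$, the entries $c_{ij}$ on $J$ all equal the same non-zero integer. This contradicts the condition on the median.

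We can therefore use $i$ as the parameter of the line. We view $J$ as a subset of $\{0,\dots,\ell-1\}$ and write $c_i$ for the corresponding entry. After removing $A$, we still have $\#J\geq0.98\,\ell$. For at least $0.9\,\ell$ values of $i$, both $i$ and $i+1$ lie in $J$, and then
\[ R(i+1)/R(i)=ac_{i+1}/c_i\quad\text{in }\F_\ell. \]
By \eqref{eqdiv}, the right-hand side takes at most $(2B/q)^2$ values. If $R(x+1)/R(x)$ were non-constant, the number of such $i$ would be at most $2s(2B/q)^2=5000\,\ell/q^2$, which is false. So the zeros and the poles of $R$ are stable under $x\mapsto x+1$. As $R$ has degree less than $\ell$, it is constant.

Thus $c_i\equiv a^uc_{i+u}$ modulo $\ell$ whenever $i$ and $i+u$ lie in $J$. Choose $u$ with $\ell^{1/3}\leq a^u<a\ell^{1/3}$. Since $(1+a^u)B<\ell$, these congruences are equalities. There is an $i$ such that $i$, $i+u$ and $i+2u$ all lie in $J$. For this $i$,
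\[ |c_i|=a^{2u}|c_{i+2u}|\geq\ell^{2/3}>B, \]
a contradiction. Hence $g=0$.

\smallskip
\emph{Third step: conclusion.}
All the $c_{ij}$ are divisible by $\ell$, so all the $b_i$ lie in $\Z[\zeta]$. A non-zero algebraic integer $z$ has $\cM(z)\geq1$. So \eqref{eqM} shows that $\beta=b_i\theta^i$ for a single $i$. As $b_i$ is an algebraic integer and all conjugates of $\theta$ have modulus at least $1$, we have $h(b_i)\leq h(\beta)<Nc$. If $Nc\leq(\log5)/12$, then $b_i$ is a root of unity by \cite{AD}. Therefore $\alpha\in\langle a\rangle_{\mathrm{div}}$.
\end{proof}

\end{document}
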